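\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
{\Large\bf Non-existence of weak solutions with square integrable stress\\[0.5ex] for the non-corotational Oldroyd-B model}
\end{center}
\begin{center}
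Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Lions and Masmoudi constructed global weak solutions with square integrable stress for the incompressible Oldroyd-B model in the corotational case $b=0$. We prove that no such theory exists when $b\ne0$, with or without damping, even for positive definite conformation tensors. For the upper and lower convected models in $\R^3$, we construct a smooth, bounded and integrable initial stress for which a fluid starting from rest has no such solution on any time interval. In fact, bounded data give no a priori control of the stress in any space $L^p_{t,x}$ with $p>1$. For every $b\neq0$ and $n=2,3$, non-existence holds for a residual set of initial stresses in $L^2(\R^n)$. The proofs use nested laminates and a weak-strong stability estimate.
\end{abstract}

\section{Introduction and the main results}

We study the large data Cauchy problem in $\R^n$, $n=2,3$, for the system
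\begin{equation}\label{m}
\left\{\begin{aligned}
&\partial_t\tau+u\cdot\nabla\tau+\beta\tau+F(\tau,\nabla u)=D(u),\\
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla\Pi=\dv\tau,\qquad \dv u=0,\\
&(u,\tau)|_{t=0}=(u_0,\tau_0).
\end{aligned}\right.
\end{equation}
The unknowns are the velocity $u$, the pressure $\Pi$ and the symmetric elastic stress $\tau$. We write $(\nabla u)_{ij}=\partial_ju_i$, denote its symmetric and skew parts by $D$ and $\Omega$, and take
\[
F(\tau,\nabla u)=\tau\Omega-\Omega\tau+b(D\tau+\tau D),\qquad -1\le b\le1 .
\]
The values $b=-1,0,1$ give the upper convected, corotational and lower convected models \cite{Old}. The damping coefficient $\beta\ge0$ is arbitrary. Positive viscosity and coupling constants have been scaled to one.

For $b\neq0$ put $a=-b$. The conformation tensor $\sigma=I+2a\tau$ satisfies
\begin{equation}\label{conf}
(\partial_t+u\cdot\nabla)\sigma=K(\nabla u)\sigma+\sigma K(\nabla u)^T-\beta(\sigma-I),\qquad K(L)=\tfrac{1+a}2L-\tfrac{1-a}2L^T .
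\end{equation}
Physical states have $\sigma>0$, and all the data constructed below have this property.

Small solutions of \eqref{m} are well understood. For $\beta>0$ they were studied by Guillop\'e and Saut \cite{GS}, Chemin and Masmoudi \cite{CM}, and Zi, Fang and Zhang \cite{ZFZ}. The damping was removed by Zhu \cite{Zhu}, and in critical Besov spaces by Chen and Hao \cite{CH} and Zhai \cite{Zhai}. For Hookean viscoelasticity, Hu and Lin \cite{HL} treated small discontinuous data, and \cite{WXYY} allows large velocity oscillations. Ill-posedness in borderline norms is studied in \cite{EM,LYZ}.

For large data, Lions and Masmoudi \cite{LM} obtained global weak solutions with $\tau\in L^\infty_tL^2_x$ when $b=0$; see also \cite{BM}. Large solutions are also available after adding stress diffusion \cite{CK} or a nonlinear relaxation \cite{Mas}. Whether the theorem of Lions and Masmoudi extends to \eqref{m} with $b\ne0$ has remained open; the question is recalled, for instance, in \cite{HL,Zhai}. For $b\ne0$ the energy
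\[
\frac12\|u\|_{L^2}^2+\frac1{4a^2}\int(\tr\sigma-\log\det\sigma-n)\,dx
\]
controls large values of $\tau$ only in $L^1$. Since the dissipation gives $\nabla u\in L^2_{t,x}$, one wants $\tau\in L^2_{t,x}$ to define $F(\tau,\nabla u)$. We show that this integrability can fail for every solution.

\begin{definition}\label{def}
A pair $(u,\tau)$ is a weak solution of \eqref{m} on $[0,T]$ if:
\begin{itemize}
\item $u\in L^\infty_tL^2\cap L^2_tH^1$, $\dv u=0$, $\tau\in L^1_{t,x}+L^2_{t,x}$ and $|\tau||\nabla u|\in L^1_{t,x}$;
\item the momentum equation, with its initial value, holds against divergence free test fields, and for almost every $t$
\begin{equation}\label{leray}
\frac12\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\le\frac12\|u_0\|_{L^2}^2-\int_0^t\!\!\int\tau:\nabla u;
\end{equation}
\item the stress equation, with its initial value, holds along almost every trajectory of the measure preserving DiPerna--Lions flow of $u$.
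\end{itemize}
We call it an $L^2$ solution if moreover $\tau\in L^2((0,T)\times\R^n)$.
\end{definition}

When $\tau\in L^2_{t,x}$, the third condition follows from the stress equation in distributions. Indeed, the commutator of $u\cdot\nabla$ with a mollifier, applied to $\tau$, tends to zero in $L^1_{loc}$ \cite{DL}, so one can compose the mollified equation with the flow and pass to the limit. Thus $L^2$ solutions include all distributional solutions with $u\in L^\infty_tL^2\cap L^2_tH^1$ and $\tau\in L^2_{t,x}$ that satisfy Leray's inequality \eqref{leray}. For $n=2$ that inequality is automatic in this class.

Our first theorem concerns bounded data.

\begin{theorem}\label{th1}
Let $n=3$, $b=\pm1$, $\beta\ge0$, $u_0=0$ and $p>1$. There is $\Lambda=\Lambda(p)$ with the following properties.

{\rm(i)} For every ball $B$, every $T\in(0,1]$ and every $R>0$, there is $\tau_0\in C_c^\infty(B)$ with $\Lambda^{-1}I\le\sigma_0\le\Lambda I$ whose solution is smooth on $[0,1]$ and satisfies
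\[
\int_0^T\!\!\int_{\R^3}(|\tau|-1)_+^p\,dx\,dt>R .
\]

{\rm(ii)} There is $\tau_0\in C^\infty\cap L^1\cap L^\infty(\R^3)$, with $\Lambda^{-1}I\le\sigma_0\le\Lambda I$ and with support of arbitrarily small measure, such that for every $T>0$ every weak solution on $[0,T]$ satisfies
\[
\int_0^T\!\!\int_{\R^3}(|\tau|-1)_+^p\,dx\,dt=\infty .
\]
In particular, the datum obtained for $p=2$ has no $L^2$ solution on any time interval.
\end{theorem}

The second theorem covers every $b\ne0$ and both dimensions, and is local in space. For $2\le q<\infty$ consider the complete metric space
\[
\cX_q=\{\tau_0\in L^2\cap L^q(\R^n):\ \tau_0=\tau_0^T,\ \sigma_0\ge\tfrac12I\}.
\]

\begin{theorem}\label{th2}
Let $n=2,3$, $0<|b|\le1$, $\beta\ge0$, $2\le q<\infty$, and let $u_0\in H^\infty$ be divergence free. There is a dense $G_\delta$ set of $\tau_0\in\cX_q$ such that, for every $T>0$, every weak solution on $[0,T]$ satisfies
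\[
\int_0^T\!\!\int_B|\tau|^q\,dx\,dt=\infty\qquad\text{for every ball }B\subset\R^n .
\]
In particular, a generic $\tau_0\in\cX_2$ has no $L^2$ solution on any time interval.
\end{theorem}

\begin{remark}
Hence $b=0$ is the only value for which $L^2$ solutions can exist for all $L^2$ data. The datum in Theorem \ref{th1}{\rm(ii)} can be taken as small as we wish in $L^1\cap L^q$, for any given $q<\infty$. So the Besov smallness conditions of \cite{CH,Zhai} cannot be replaced by smallness in these spaces, even if one only asks for a local $L^2$ solution.
\end{remark}

\begin{remark}
The datum in Theorem \ref{th1}{\rm(ii)} has unbounded support, and no bound on its derivatives is claimed. We do not prove non-existence for a single $C_c^\infty$ datum, nor for bounded data when $n=2$ or $0<|b|<1$. The theorems also leave room for solutions whose stress is only integrable. Theorem \ref{th1} shows that, within Definition \ref{def}, no exponent larger than one can be expected.
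\end{remark}

\noindent{\bf Scheme of the proof and organization of the paper.}
By a weak-strong stability estimate, it suffices to find smooth solutions whose stress becomes very large. We look for them among nested laminates. As the scales separate, their fine structure obeys an ordinary differential system. Section 2 proves the stability estimate and justifies this limit.

For $b=\pm1$ and planar motions in $\R^3$, a family of laminates behaves exactly like a linear network of springs and dashpots joined in series and in parallel. In Section 3 we use two networks. One concentrates the stress exponentially in its depth, but needs a long time to do so. The other compresses the first, which speeds up its clock, at a subexponential cost in volume. This gives Theorem \ref{th1}.

In Section 4 we insert thin, highly stressed layers into a given smooth flow. They hardly disturb the flow, and their stress is multiplied by a power of their deformation, with exponent proportional to $|b|$. This gives Theorem \ref{th2}.

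Several ideas come from elsewhere. The equilibrium of the concentrating network is a staircase laminate in the sense of Faraco \cite{Far}, a device for producing the loss of integrability found by Meyers \cite{Mey} for elliptic equations. Viscoelastic composites and sequential neo-Hookean laminates appear in \cite{FS,dB}. Treating fast phases as independent variables of the exact equations is taken from nonlinear geometric optics \cite{JMR}. Relative energy was used for Hookean flows in \cite{HW}. Summing norm inflation examples is a method used in \cite{BL,ACM}.

\medskip
\noindent{\bf Notations.}
We write $\T=\R/\mathbb Z$, $H^\infty=\bigcap_sH^s$, $\|\cdot\|_s$ for the $H^s$ norm and $\|\cdot\|=\|\cdot\|_0$. A smooth solution belongs to $C([0,T];H^\infty)$. A dot is a time derivative along trajectories. The stress equation reads $\dot\tau=\mathcal C(\tau,\nabla u)$, where
\[
\mathcal C(\tau,L)=K(L)\tau+\tau K(L)^T+\tfrac12(L+L^T)-\beta\tau .
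\]
For a unit vector $\nu$, the map $\cP_\nu S=((I-\nu\otimes\nu)S\nu)\otimes\nu$ is the orthogonal projection of matrices onto shears with normal $\nu$.

\section{Preliminaries}

We first recall the classical local theory (compare \cite{GS,CM}) in the form that we need. Consider
\begin{equation}\label{gen}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\Pi=\dv l(z),\quad\dv u=0,\qquad \partial_tz+u\cdot\nabla z=f_0(z)+f_1(z)\nabla u ,
\end{equation}
where $l$ is linear and $f_0,f_1$ are polynomial. The components of $z$ are real, or take values in an algebra $H^k(\T)$, $k\ge1$. Sobolev norms of $z$ are measured from a constant zero of $f_0$.

\begin{lemma}\label{local}
{\rm(a)} Data in $H^\infty$ give a unique local smooth solution of \eqref{gen}, depending smoothly on parameters. It continues as long as $\|z\|_{L^\infty_{t,x}}+\|\nabla u\|_{L^2_tL^\infty}$ is finite.

{\rm(b)} Let $s\ge n+2$ be an integer. Suppose that two smooth pairs have the same initial value and solve \eqref{gen} on $[0,T]$ up to errors of size $\eps$ in $L^2_tH^{s-1}\times L^2_tH^s$. If one of them is bounded by $C_0$ in $L^\infty_tH^{s+1}$ and $\eps\le\eps_0(C_0,T)$, their difference satisfies
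$\|(\tilde u,\tilde z)\|_{L^\infty_tH^s}+\|\nabla\tilde u\|_{L^2_tH^s}\le C(C_0,T)\eps$.
\end{lemma}

Both parts are the usual $H^s$ energy estimate with Moser's inequalities. The highest derivative of $\nabla u$ in the second equation is absorbed by the viscosity.

\subsection{Weak-strong stability}

\begin{proposition}\label{ws}
Let $b\neq0$, and let $(\bar u,\bar\tau)$ be a smooth solution of \eqref{m} on $[0,T]$ with $\bar\sigma_0\ge cI$, $c>0$. Let $\Phi(x,\tau)\ge0$ be measurable in $x$ and continuous in $\tau$, and suppose $\int_0^T\!\int\Phi(x,\bar\tau)>R$. There is $r>0$ such that every weak solution on $[0,T]$ with $u_0=\bar u_0$, $\sigma_0\ge0$ and $\|\tau_0-\bar\tau_0\|\le r$ satisfies $\int_0^T\!\int\Phi(x,\tau)>R$.
\end{proposition}

\begin{proof}
Put $w=u-\bar u$. Test the momentum equation for $u$ with $\bar u$, test the one for $\bar u$ with $w$, and use \eqref{leray}. This gives
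\begin{equation}\label{relkin}
\frac12\|w(t)\|^2+\int_0^t\|\nabla w\|^2\le-\int_0^t\!\!\int(\tau-\bar\tau):\nabla w+C\int_0^t\|w\|^2 .
\end{equation}
By \eqref{conf}, $\bar\sigma^{-1}$ is bounded. Along almost every trajectory of $u$, the matrices $\sigma$ and $\bar\sigma$ solve \eqref{conf} with the respective generators
\[
K_1=K(\nabla u),\qquad K_2=K(\nabla\bar u)+\tfrac12(w\cdot\nabla\bar\sigma)\bar\sigma^{-1},
\]
which are integrable in time. On the same trajectory define $Z$ by
\[
\dot Z=K_1Z+ZK_2^T-\beta(Z-I),\qquad Z(0)=\sigma_0^{1/2}\bar\sigma_0^{1/2}.
\]
The matrix $\left(\begin{smallmatrix}\sigma&Z\\Z^T&\bar\sigma\end{smallmatrix}\right)$ solves a Lyapunov equation with nonnegative initial value and nonnegative source $\beta\left(\begin{smallmatrix}I&I\\I&I\end{smallmatrix}\right)$. It is therefore nonnegative. So is the congruent matrix $\left(\begin{smallmatrix}V&Y\\Y^T&\bar\sigma\end{smallmatrix}\right)$, where $V=\sigma-Z-Z^T+\bar\sigma$ and $Y=Z-\bar\sigma$. With $\rho=\tr V$ we obtain
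\begin{equation}\label{rho}
|V|\le\rho,\qquad|Y|\le C\sqrt\rho,\qquad|\sigma-\bar\sigma|=|V+Y+Y^T|\le\rho+C\sqrt\rho .
\end{equation}
A direct computation gives
\begin{align*}
\dot\rho+\beta\rho&=2\tr\big(K_1(\sigma-Z)\big)+2\tr\big(K_2(\bar\sigma-Z^T)\big)\\
&=2\tr\big(K(\nabla w)(\sigma-\bar\sigma-Y)\big)+2\tr\big(K(\nabla\bar u)V\big)-\tr\big((w\cdot\nabla\bar\sigma)\bar\sigma^{-1}Y^T\big)\\
&\le4a^2(\tau-\bar\tau):\nabla w+C(|\nabla w|+|w|)\sqrt\rho+C\rho .
\end{align*}
Also $\rho(0)=|\sigma_0^{1/2}-\bar\sigma_0^{1/2}|^2\le c^{-1}|\sigma_0-\bar\sigma_0|^2$. Gronwall's lemma on each trajectory shows first that $\rho\in L^\infty_tL^1$. Now integrate over all trajectories, divide by $4a^2$ and add \eqref{relkin}. The terms $(\tau-\bar\tau):\nabla w$ cancel, and we find
\[
\|w(t)\|^2+\int\rho(t)\le C\|\tau_0-\bar\tau_0\|^2 ,
\]
with $C$ independent of the weak solution. By \eqref{rho}, $\tau\to\bar\tau$ in measure as $\tau_0\to\bar\tau_0$ in $L^2$. Fatou's lemma concludes the proof.
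\end{proof}

\subsection{Nested laminates}

Fix unit vectors $\eta_1,\dots,\eta_d$. We call $\eta_j$ the direction of the variable $\theta_j\in\T$. For a function on $\T^d$, let $E_j$ be the average over $\theta_{j+1},\dots,\theta_d$, and put $\delta_j=E_j-E_{j-1}$. Given a trace free matrix $L_0(t)$, the \emph{cell problem} for $\tau(t,\theta)$ is
\begin{equation}\label{cell}
\dot\tau=\mathcal C(\tau,L_d),\qquad L_j=L_{j-1}-\cP_{\nu_j}\delta_j\tau,\qquad \nu_j=\frac{A_{j-1}^{-T}\eta_j}{|A_{j-1}^{-T}\eta_j|},\qquad\dot A_j=L_jA_j,
\end{equation}
with $A_j(0)=I$. The second equation expresses continuity of the tangential traction across the layers of the $j$-th scale. We write $L=L_d$ and $A=A_d$. We shall also use the \emph{free} cell problem, in which $L_0=-\cP_{e_2}E_0\tau$.

The matrices $L_j,A_j$ depend only on $\theta_1,\dots,\theta_j$. Differentiating in time, one checks that
\begin{equation}\label{shear}
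A_j=A_{j-1}(I+\omega_j\otimes\eta_j),\qquad\dot\omega_j=\frac{A_{j-1}^{-1}(L_j-L_{j-1})\nu_j}{|A_{j-1}^{-T}\eta_j|},\qquad\omega_j\perp\eta_j,\quad E_{j-1}\omega_j=0 .
\end{equation}

\begin{lemma}\label{celllemma}
Let $\tau_0\in L^\infty(\T^d)$ with $\sigma_0\ge0$. The cell problem with $L_0\in L^2(0,T)$, and the free cell problem, have a unique bounded solution on $[0,T]$. The bound is uniform for bounded sets of $\tau_0$ and $L_0$. On such sets the solution depends continuously on $\tau_0$ in $L^2(\T^d)$. It is smooth in $\theta$ and in parameters if the data are.
\end{lemma}

\begin{proof}
This is an ordinary differential equation in $L^\infty(\T^d)$ which preserves $\sigma\ge0$. Orthogonality of the increments gives $E_j(L:\tau)=L_j:E_j\tau-\sum_{i>j}E_j|\cP_{\nu_i}\delta_i\tau|^2$. Hence
\[
\frac d{dt}E_j\tr\sigma\le4a^2L_j:E_j\tau+\beta n,\qquad L_j:E_j\tau\le|L_{j-1}||E_j\tau|+\tfrac14|E_{j-1}\tau|^2\quad(j\ge1).
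\]
In the free case $L_0:E_0\tau\le0$. Since $|E_j\tau|\le C(1+E_j\tr\sigma)$, induction on $j$ bounds $E_j\tau$ in $L^\infty$ and $L_j$ in $L^2_tL^\infty$. Differences and derivatives of solutions then satisfy linear equations with coefficients in $L^1_tL^\infty$.
\end{proof}

A \emph{multiscale solution} is a pair $u\in C([0,T];H^\infty(\R^n))$, $\tau\in C([0,T];H^\infty(\R^n\times\T^d))$ such that
\begin{equation}\label{macro}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\Pi=\dv E_0\tau,\qquad\dv u=0,
\end{equation}
and such that \eqref{cell} holds along every trajectory $X(t,y)$ of $u$, with $L_0=\nabla u$. We often regard its components as functions of the label $y$.

\begin{proposition}\label{real}
Let $(\bar u,\bar\tau)$ be a multiscale solution on $[0,T]$, and put $\phi_N(y)=(N^j\eta_j\cdot y)_{j\le d}$. For large $N$ and every $\vartheta\in\T^d$, the solution of \eqref{m} with data $\big(\bar u_0(y),\bar\tau_0(y,\vartheta+\phi_N(y))\big)$ is smooth on $[0,T]$. The position, deformation gradient and stress of the particle $y$ differ from
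\[
\bar X(t,y),\qquad\bar A(t,y,\vartheta+\phi_N(y)),\qquad\bar\tau(t,y,\vartheta+\phi_N(y))
\]
by quantities that tend to zero as $N\to\infty$, uniformly in $(t,y,\vartheta)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the exact equations.} Write the whole family of solutions in Lagrangian variables, as functions of $(y,\theta)\in\Y=\R^n\times\T^d$, where $\theta=\vartheta+\phi_N(y)$. Put $\nabla^N=\nabla_y+\sum_jN^j\eta_j\partial_{\theta_j}$. The velocity $v$, velocity gradient $L$, deformation gradient $A$, stress $\tau$ and pressure $\pi$ satisfy
\begin{equation}\label{lag}
\partial_tv=\dv^N(SA^{-T}),\quad S=L+\tau-\pi I,\qquad\nabla^Nv=LA=\partial_tA,\qquad\partial_t\tau=\mathcal C(\tau,L),
\end{equation}
with $\tr L=0$ and $\det A=1$. The initial values of $(v,A,\tau)$ do not depend on $N$.

Let $\cG^N$ be the closure of the range of $\nabla^N$ in $L^2(\Y)$. Let $P^N$ and $\cQ$ be the orthogonal projections onto $\cG^N$ and $A^{-T}\cG^N$. The usual formula for the pressure becomes
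\begin{equation}\label{press}
\pi=\sum_i(\cQ f^i)_i,\qquad f^i=\text{the $i$-th row of }\tau-v\otimes v .
\end{equation}

\emph{Step 2: uniform bounds.} All norms are now taken on $\Y$. Fix an integer $s>(n+d)/2+2$. We work on an interval on which
\begin{equation}\label{boot}
\|(v,A-I,\tau)\|_{L^\infty_tH^{s-1}}+\|L\|_{L^2_tH^{s-1}}\le C_0,
\end{equation}
where $C_0-1$ is the value of the same expression for the multiscale solution on $[0,T]$. Implicit constants may depend on $C_0$ but not on $N$. Put $\mathcal E=\|(v,A-I,\tau)\|_s$.

For a vector field $f$ we have $\cQ f=A^{-T}G$, where $G\in\cG^N$ solves $P^N(A^{-1}A^{-T}G-A^{-1}f)=0$. The derivatives $\partial^\alpha=\partial^\alpha_{y,\theta}$ commute with $P^N$. Differentiate this equation, test with $\partial^\alpha G$, and induct on $|\alpha|$. The result is
\[
\|\cQ f\|_{s-1}\lesssim\|f\|_{s-1},\qquad\|\cQ f\|_s\lesssim\|f\|_s+\mathcal E\|f\|_{s-1}.
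\]
Therefore $\|\pi\|_{s-1}\lesssim1$ and $\|\pi\|_s\lesssim\mathcal E$. Since $H^{s-1}$ is an algebra, for $|\alpha|\le s$ we have
\[
\|\partial^\alpha(SA^{-T})-(\partial^\alpha S)A^{-T}\|+\|\partial^\alpha(LA)-(\partial^\alpha L)A\|\lesssim(1+\|L\|_{s-1})\mathcal E .
\]
Moreover $(\partial^\alpha S)A^{-T}:(\partial^\alpha L)A=|\partial^\alpha L|^2+\partial^\alpha\tau:\partial^\alpha L$. Apply $\partial^\alpha$ to the first equation of \eqref{lag} and test with $\partial^\alpha v$. The other equations give $\|\partial_t(A,\tau)\|_s\lesssim\|L\|_s+(1+\|L\|_{s-1})\mathcal E$. Together these yield
\[
\frac d{dt}\mathcal E^2+\|L\|_s^2\lesssim(1+\|L\|_{s-1}^2)\mathcal E^2 .
\]
Thus $\sup_t\mathcal E+\|L\|_{L^2_tH^s}\lesssim1$.

\emph{Step 3: consistency.} The symbol of $P^N$ is the projection onto $\xi+\sum_jN^jk_j\eta_j$, where $(\xi,k)$ is dual to $(y,\theta)$. By dominated convergence, $P^N$ converges strongly to the projection onto
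\[
\cG^\infty=\{G:\ E_0G\text{ is a gradient in }y,\ \ \delta_jG\parallel\eta_j\text{ for all }j\}.
\]
By \eqref{shear}, $\delta_j\bar A^T=\eta_j\otimes\bar A_{j-1}\omega_j$ and $\delta_j\bar A^{-1}=-\omega_j\otimes\bar A_{j-1}^{-T}\eta_j$. The first annihilates $\nu_j$ and the second annihilates $\nu_j^\perp$. Orthogonality of increments therefore gives, for any vector field $h$,
\begin{equation}\label{divcurl}
\begin{aligned}
\delta_jh\parallel\nu_j\ \ \forall j\quad&\Longrightarrow\quad E_j(\bar A^Th)=\bar A_j^TE_jh,&&\delta_j(\bar A^Th)\parallel\eta_j,\\
\delta_jh\perp\nu_j\ \ \forall j\quad&\Longrightarrow\quad E_j(\bar A^{-1}h)=\bar A_j^{-1}E_jh,&&\delta_j(\bar A^{-1}h)\perp\eta_j .
\end{aligned}
\end{equation}
Set $\bar\pi=\bar\Pi+\sum_j\nu_j\cdot(\delta_j\bar\tau)\nu_j$, $\bar S=\bar L+\bar\tau-\bar\pi I$ and $\bar\Sigma=\bar S\bar A^{-T}$. Then $(\delta_j\bar S)\nu_j=0$ by \eqref{cell}. Apply \eqref{divcurl} to the rows of $\bar S$. It shows that \eqref{macro} reads $\partial_t\bar v=\dv_yE_0\bar\Sigma$, and that the rows of $\bar\Sigma-E_0\bar\Sigma$ are orthogonal to $\cG^\infty$. Hence
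\begin{equation}\label{cons1}
\|P^N(\bar\Sigma-E_0\bar\Sigma)\|=o(1).
\end{equation}
Here and below $o(1)$ is uniform in $t$, because the barred quantities are continuous curves in $L^2$.

Let $h^i$ be the sum of the Eulerian gradient part of $E_0\bar f^i$ and of $\sum_j(\nu_j\cdot\delta_j\bar f^i)\nu_j$. Then $\bar\pi=\sum_ih^i_i$. By \eqref{divcurl} and Piola's identity, $G=\bar A^Th^i$ lies in $\cG^\infty$ and $G'=\bar A^{-1}(\bar f^i-h^i)$ is orthogonal to it. Up to errors $O(\|A-\bar A\|)+o(1)$ in $L^2$, we thus have
\[
h^i=A^{-T}P^NG,\qquad\bar f^i-h^i=A(I-P^N)G' .
\]
These two fields lie in the range and in the kernel of $\cQ$, respectively. By \eqref{press},
\begin{equation}\label{cons2}
\|\pi-\bar\pi\|\lesssim\|(v-\bar v,A-\bar A,\tau-\bar\tau)\|+o(1).
\end{equation}

\emph{Step 4: convergence.} Let $W_j(t,y,\theta_1,\dots,\theta_j)$ be the mean zero primitive of $\bar A_{j-1}\omega_j$ in $\theta_j$. Put $\tilde v=v-\bar v-\sum_jN^{-j}\partial_tW_j$. Up to $O(N^{-1})$ in $L^2$,
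\[
\nabla^N\tilde v=LA-\bar L\bar A,\qquad\partial_t\tilde v=\dv^N(SA^{-T}-E_0\bar\Sigma).
\]
Test the second identity with $\tilde v$. By \eqref{cons1} we may replace $E_0\bar\Sigma$ by $\bar\Sigma$, with an error $o(1)\|\nabla^N\tilde v\|$. The principal term is $(S-\bar S):(L-\bar L)$, which contains no pressure. The other terms contain $A-\bar A$ or an $o(1)$ factor, and in them we use \eqref{cons2}. For $\tilde{\mathcal E}=\|(\tilde v,A-\bar A,\tau-\bar\tau)\|$ we obtain
\[
\frac d{dt}\tilde{\mathcal E}^2+\|L-\bar L\|^2\lesssim\tilde{\mathcal E}^2+o(1),\qquad\tilde{\mathcal E}(0)=O(N^{-1}).
\]
Gronwall's lemma and interpolation with Step 2 give convergence in the norms of \eqref{boot}. So \eqref{boot} holds with strict inequality for large $N$, and Lemma \ref{local}(a) extends the solutions to $[0,T]$. Uniform convergence follows from $H^{s-1}\subset L^\infty$.
\end{proof}

\section{The proof of Theorem \ref{th1}}

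Here $n=3$, and $a=1$ until Section \ref{complete1}. Times are at most one. We use \emph{planar} cells: $\sigma e_3=e_3$, $Le_3=L^Te_3=0$, and each direction is either $e_3$ or orthogonal to $e_3$. The free cell problem preserves this structure. If $\eta_j=e_3$, then $L_j=L_{j-1}$.

\subsection{Linear networks}

Fix the first few variables of a planar cell, and let $\bar A(t)$ be the corresponding matrix $A_j$. Suppose that the datum depends only on those remaining variables whose direction is $e_3$ (\emph{parallel} variables) or one fixed $\eta\perp e_3$ (\emph{series} variables). We call this part of the cell a \emph{network}. Averages $\langle\cdot\rangle$ and $L^2$ norms are taken over its variables. Let $\cS$ be the sum of $\delta_j$ over its series variables. This is an orthogonal projection with $\cS1=0$.

Let $\eta^\perp$ be a unit vector orthogonal to $\eta$ and $e_3$. By \eqref{shear}, $A=\bar A(I+w\,\eta^\perp\otimes\eta)$ for a scalar function $w$. Put
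\[
\ell=|\bar A\eta^\perp|=|\bar A^{-T}\eta|,\qquad\kappa=\ell^{-2}\bar A\eta^\perp\cdot\bar A\eta .
\]
Use the frame $(\eta^\perp,\eta)$ for labels, and the orthonormal frame $\ell^{-1}(\bar A\eta^\perp,\bar A^{-T}\eta)$ at time $t$. In these frames the planar blocks of the deformation gradient and of its logarithmic derivative are
\[
\begin{pmatrix}\ell&\ell(w+\kappa)\\0&\ell^{-1}\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\dot\ell/\ell&\ell^2(\dot w+\dot\kappa)\\0&-\dot\ell/\ell\end{pmatrix}.
\]
Equations \eqref{conf} and \eqref{cell} therefore give, for the components in the moving frame,
\[
\frac d{dt}(e^{\beta t}\ell^2\sigma_{22})=\beta e^{\beta t}\ell^2,\qquad\dot\sigma_{12}+\beta\sigma_{12}=\ell^2\sigma_{22}(\dot w+\dot\kappa),\qquad\ell^2\dot w=-\tfrac12\cS\sigma_{12}.
\]
Define $m=\frac12\sigma_{22}(0)$, $g=\frac12\sigma_{12}(0)$, $h=\frac12e^{\beta t}\sigma_{12}$, and
\[
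r(t)=\frac\beta2\int_0^te^{\beta t'}\ell^2\,dt',\qquad\vs(t)=\int_0^te^{-\beta t'}\ell^{-2}\,dt' .
\]
With a prime for the derivative in the intrinsic time $\vs$, we get the linear system
\begin{equation}\label{net}
w'=-\cS h,\qquad h'=(m+r)(w'+\kappa'),\qquad w(0)=0,\quad h(0)=g .
\end{equation}
By a \emph{phase} $(m,g)$ we mean a set on which the planar block of $\sigma_0$ equals $2\left(\begin{smallmatrix}m+g^2/m&g\\g&m\end{smallmatrix}\right)$.

Both our networks are \emph{staircases with ratio $f$}. This means that the $j$-th phase occupies the set where $\theta_1,\dots,\theta_{j-1}\in[0,f)$ and $\theta_j\in[f,1)$. The \emph{last set} is the one where all the variables of the staircase lie in $[0,f)$.

\subsection{The concentrating network}

Fix $\Gamma>2$ with $\Gamma^{p-1}\ge2^{p+3}$. Take a staircase with ratio $1/(2\Gamma)$ and $2k$ variables, alternately series and parallel, beginning with a series variable. Put $m=2\Gamma-1$ on the odd phases, $m=\Gamma/(2\Gamma-1)$ on the even phases, and $m=\Gamma$ on the last set $Q$. Thus $\frac12\le m\le2\Gamma$ and $|Q|=(2\Gamma)^{-2k}$.

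The network $\mathcal N_k$ consists of two copies of this staircase, with $g=m$ and $g=-m$. They occupy the two halves of one more parallel variable, placed before the others.

\begin{lemma}\label{conc}
Suppose that $\mathcal N_k$ evolves on $[0,t_1]$ with $r(t_1)\le r_0:=1/(8\log2\Gamma)$. Then
\begin{equation}\label{upper}
\langle|\sigma|\rangle\le C\sup_{[0,t_1]}|\bar A|^8 .
\end{equation}
If also $\vs(t_1)\ge\vs_0:=2(k+1)\log2\Gamma$ and $k$ is large, then
\begin{equation}\label{lower}
\int_0^{t_1}\langle|\sigma|^p\rangle\,dt\ge c\,4^k\min_{[0,t_1]}\ell^{2p+2}.
\end{equation}
The constants depend only on $\Gamma,p,\beta$.
\end{lemma}

\begin{proof}
By \eqref{net}, $h=g+(m+r)(w+\kappa)-\int(w+\kappa)\,dr$. Since $\cS w=w$,
\[
\|w\|'\le-\tfrac12\|w\|+r_0\sup\|w\|+C(1+\sup|\kappa|).
\]
As $r_0\le\frac14$ and $|\kappa|\le|\bar A|^2$, this gives $\|w\|\le C\sup|\bar A|^2$. Now \eqref{conf} integrates to
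\begin{equation}\label{duh}
\sigma(t)=e^{-\beta t}A\sigma_0A^T+\beta\int_0^te^{-\beta(t-t')}A(t,t')A(t,t')^T\,dt',
\end{equation}
where $A(t,t')=\bar A(t)\big(I+(w(t)-w(t'))\eta^\perp\otimes\eta\big)\bar A(t')^{-1}$. This proves \eqref{upper}.

Let $w^\pm$ be the shears in the two copies. Then $z=\frac12(w^+-w^-)$ solves \eqref{net} on one staircase, with $\kappa=0$ and $g=m$. Hence
\[
z''=-\cS(mz')-rz',\qquad z'(0)=-\cS m .
\]
Let $z^0$ be the solution for $r=0$. Since $r$ is independent of $\theta$,
\begin{equation}\label{factor}
(z^0)'=\exp\Big(\int_0^\vs r\,d\vs\Big)z',\qquad(z^0)'=-\cS\big(m(z^0+1)\big),\qquad\|z'\|\le2\Gamma .
\end{equation}

We next write down the equilibrium of $z^0+1$. Define $U=\Gamma^j/(2\Gamma-1)$ on phase $2j-1$, $U=\Gamma^j$ on phase $2j$, and $U=\Gamma^k$ on $Q$. Backward induction gives the following averages of $(U,mU)$. They are $(\Gamma^j,\Gamma^{j+1})$ on the set left after removing the first $2j$ phases, and $(\Gamma^j,\Gamma^j)$ on the set left after removing the first $2j-1$ phases. So $\langle U\rangle=1$, the parallel increments of $U$ vanish, and the series increments of $mU$ vanish. In other words,
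\[
\cS(U-1)=U-1,\qquad\cS(mU)=0 .
\]
In particular $\langle mU^2\rangle=\langle mU\rangle=\Gamma$. Since $m\ge\frac12$, the second identity in \eqref{factor} gives
\[
\|z^0+1-U\|\le\sqrt{2\Gamma}\,e^{-\vs/2}.
\]

All these functions are constant on $Q$, and $|Q|^{-1/2}=(2\Gamma)^k$. Therefore $z^0(\vs_0)\ge\Gamma^k-2\ge\Gamma^k/2$ on $Q$. Integrate the first identity in \eqref{factor} by parts and use $e^{r_0\vs_0}\le2^k$. On $Q$ we find
\[
\max_{[0,\vs_0]}|z|\ge\tfrac14(\Gamma/2)^k,\qquad|z'|\le(2\Gamma)^{k+1},\qquad z(0)=0 .
\]
Consequently $|z+1|\ge\frac1{16}(\Gamma/2)^k$ on $Q$ during a subinterval of $[0,\vs_0]$ of length at least $c4^{-k}$.

In the two copies $\sigma_0\ge(\eta\pm\eta^\perp)\otimes(\eta\pm\eta^\perp)$. The first components of $A(\eta\pm\eta^\perp)$ are $\ell(w^\pm+\kappa\pm1)$, and they differ by $2\ell(z+1)$. By \eqref{duh}, at each time $|\sigma|\ge c\ell^2(z+1)^2$ on at least one copy of $Q$. Since $dt\ge\ell^2d\vs$, the integral in \eqref{lower} is at least
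\[
c\,4^{-k}(2\Gamma)^{-2k}(\Gamma/2)^{2pk}\min\ell^{2p+2}=c\,(\Gamma^{p-1}2^{-p-2})^{2k}\min\ell^{2p+2}.
\]
The choice of $\Gamma$ gives \eqref{lower}.
\end{proof}

\subsection{The driving network}

Lemma \ref{conc} needs an intrinsic time of order $k$. We now provide it within a fixed physical time, by making $\ell$ small.

\begin{lemma}\label{drive}
There is $\Lambda=\Lambda(p)$ such that, for all $T\in(0,1]$ and $R>0$, some smooth planar datum with $\Lambda^{-1}I\le\sigma_0\le\Lambda I$ gives a solution of the free cell problem with $\int_0^TE_0(|\tau|-1)_+^p\,dt>R$.
\end{lemma}

\begin{proof}
We may decrease $T$ so that $\beta e^\beta T\le r_0$. For a large integer $J$ put
\[
f=e^{-J^2},\qquad W=J^6,\qquad k=J^4 .
\]
Take a staircase with ratio $f$ and $2J-1$ variables, alternately parallel and series, beginning and ending with a parallel variable. Its frame $(\eta^\perp,\eta)$ is $(e_1,e_2)$. The odd phases are $(1,-1)$ and the even phases are $(2,0)$. Fill the last set with $\mathcal N_k$, using new variables and
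\[
\eta^\perp=(1+W^2)^{-1/2}(-W,1,0).
\]
The eigenvalues of $\sigma_0$ are bounded above and below in terms of $\Gamma$ alone.

On the phases of the outer staircase $A=I+w\,e_1\otimes e_2$. On its last set the mean deformation is $\bar A=I+x(t)e_1\otimes e_2$. Equations \eqref{net} hold for the outer staircase with $\ell=1$ and $\kappa=0$, with two changes. First, $\cS$ is replaced by $E_0+\cS$, because the cell is free. Second, on the last set $h$ is replaced by $h_*=e^{\beta t}\langle e_1\cdot\tau e_2\rangle$, which we treat as a source.

This is a finite linear system for $x$ and the values $(w_i,h_i)$ on the phases. Its coefficient matrix is $O(J)$ in the maximum norm. On the set left after removing $j\le2J-2$ phases, $E_jh$ equals $h_{j+1}$ up to $O(f)$ times the largest of the $|h_i|$ and $|h_*|$. The operator $E_{2J-1}$ does not occur, since the last variable is parallel. Let $z_j$ be the shear of phase $2j-1$ in the system with $f=0$. Gronwall's lemma gives
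\begin{equation}\label{pert}
|x-z_J|+|x'-z_J'|\le fe^{CJ}(1+\sup|h_*|),
\end{equation}
where primes refer to the intrinsic time of the outer staircase, which is comparable to $t$.

For $f=0$, phase $2j$ also has shear $z_j$, and $z_j'=z_{j-1}'+h_{2j-2}-h_{2j-1}$, with $z_0=h_0=0$. Hence $V_j=\exp(\int_0^\vs(1+r)\,d\vs)\,z_j'$ satisfies $V_j'=V_{j-1}'+V_{j-1}$ and $V_j(0)=j$. Therefore
\[
V_J=\sum_{i=1}^J\binom Ji\frac{\vs^{i-1}}{(i-1)!},\qquad0\le V_J'\le JV_J .
\]
It follows that
\begin{equation}\label{zJ}
0\le z_J'\le J(1+z_J),\qquad z_J|_{t=T}\ge c_TJ^7 .
\end{equation}

Let $t_1$ be the first time at which $x\in\{-1,W\}$, or $t_1=T$ if there is none before $T$. For the inner network,
\[
\ell^2=\frac{1+(W-x)^2}{1+W^2}\in\Big[\frac1{2W^2},2\Big]\qquad\text{on }[0,t_1].
\]
Its function $r$ is thus at most $r_0$, and \eqref{upper} gives $|h_*|\le CW^8$. For large $J$ the right side of \eqref{pert} is then at most $\frac12$. By \eqref{zJ}, $x(t_1)=W$ and $|\dot x|\le CJW$ on $[0,t_1]$.

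So $x$ spends a time at least $c/(JW)$ in $[W-1,W]$, where $\ell^{-2}\ge W^2/2$. The intrinsic time of the inner network reaches $cW/J=cJ^5\ge\vs_0$. By \eqref{lower},
\[
\int_0^TE_0|\sigma|^p\,dt\ge c\,e^{-2J^3}W^{-2p-2}\,4^{J^4}\longrightarrow\infty\qquad(J\to\infty).
\]
Fix $J$ large. Mollifying the datum in $\theta$ preserves planarity and the bounds on $\sigma_0$, and Lemma \ref{celllemma} concludes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th1}}\label{complete1}

Lemma \ref{drive} also holds for $a=-1$. Indeed, conjugation by the rotation through $\pi/2$ about $e_3$ fixes planar skew matrices and changes the sign of planar trace free symmetric ones. It thus maps a solution $\sigma$ of \eqref{conf} for $a=1$ to one for $a=-1$, with the same $L$. The new stress is $\tau-(\tr\tau)(I-e_3\otimes e_3)$. It has the same norm and the same projections $\cP_{\nu_j}$, $\cP_{e_2}$ as $\tau$.

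\medskip
\emph{Proof of (i).} Let $\tau_0^*$ be given by Lemma \ref{drive}. For $0\le\lambda\le1$, let $\tau^\lambda$ solve the free cell problem with datum $\lambda\tau_0^*$. We combine six copies so that the mean stress is a pressure.

Let $P$ be the cyclic permutation of the axes, and put $O_{il}=P^i\,{\rm diag}((-1)^l,1,1)$ for $i=0,1,2$ and $l=0,1$. Use the following variables, in this order: $\alpha$ with direction $e_1$; then $\alpha_i$ with direction $P^ie_2$; then six copies $\theta^{il}$ of the variables of $\tau_0^*$, with directions $O_{il}\eta_j$. Let $\psi\in C^\infty(\T;[0,1])$ be supported in $(0,\frac13)$ and equal to one on an arc. Let $\chi\in C_c^\infty(B;[0,1])$ be equal to one on a ball. Put
\[
\tau=\sum_{i,l}O_{il}\,\tau^{\lambda_{il}}(t,\theta^{il})\,O_{il}^T,\qquad\lambda_{il}=\chi(x)\,\psi(\alpha-\tfrac i3)\,\psi(\alpha_i-\tfrac l2).
\]
The six terms have disjoint supports, and $\Lambda^{-1}I\le\sigma_0\le\Lambda I$.

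The sum of a planar matrix and its mirror image is diagonal. So the average of $\tau$ at fixed $\alpha$ is diagonal, and is annihilated by $\cP_{e_1}$, $\cP_{e_2}$ and $\cP_{e_3}$. With $L_0=0$, the variable $\alpha$ therefore produces no shear, and $\alpha_i$ imposes exactly the rotated free condition on each copy. Thus $\tau$ solves \eqref{cell}.

The total average $E_0\tau$ is the sum of the three cyclic permutations of a diagonal matrix, hence a multiple of $I$. So $(0,\tau)$ is a multiscale solution on $[0,1]$. The set where $\lambda_{00}=1$ has a positive measure which does not depend on $\tau_0^*$. We can therefore choose $\tau_0^*$ so that $\int_0^T\!\int E_0(|\tau|-1)_+^p>R$. Apply Proposition \ref{real} and Fatou's lemma. For large $N$ the integral in (i), averaged over $\vartheta$, exceeds $R$. It then exceeds $R$ for some $\vartheta$.

\medskip
\emph{Proof of (ii).} Given $\eps>0$, we construct data $\tau_0^k\in C_c^\infty$ whose solutions are smooth on $[0,1]$ and satisfy
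\begin{equation}\label{ind}
\int_0^{1/k}\!\!\int(|\tau|-1)_+^p>k .
\end{equation}
The first datum is given by (i), in a ball of measure at most $\eps$. Given $\tau_0^k$, let $r_k$ be a radius furnished by Proposition \ref{ws} for \eqref{ind}, with $r_k\le r_{k-1}/2$ if $k>1$.

By (i), choose a datum satisfying \eqref{ind} with $k+1$ in place of $k$. Take its ball so small that its measure is at most $2^{-k}\eps$ and the $L^2$ norm of the datum is at most $r_k/2$. Let $\tau_0^{k+1}$ be the sum of $\tau_0^k$ and a translate of this datum. As the translation tends to infinity, the sum of the two smooth solutions solves \eqref{m} up to errors that tend to zero in every $L^2_tH^s$. By Lemma \ref{local} and Fatou's lemma, $\tau_0^{k+1}$ has the required properties for large translations. We take the balls disjoint and tending to infinity.

The limit $\tau_0$ is smooth, satisfies $\Lambda^{-1}I\le\sigma_0\le\Lambda I$, and has support of measure at most $2\eps$. Also $\|\tau_0-\tau_0^k\|\le r_k$ for every $k$. Any weak solution on $[0,T]$ therefore satisfies \eqref{ind} for all $k\ge1/T$. This proves Theorem \ref{th1}.\hfill$\square$

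\section{The proof of Theorem \ref{th2}}

Now $n=2,3$ and $0<|a|\le1$. We use one fast variable, with direction $\eta$ and normal $\nu$.

\subsection{The dynamics of a stiff layer}

Along a trajectory of a multiscale solution put $L^\flat=\nabla u-2\cP_\nu D(u)$, with symmetric and skew parts $D^\flat,\Omega^\flat$. Then $D^\flat\nu\parallel\nu$ and $\dot\nu=\Omega^\flat\nu$. Let $\dot O=\Omega^\flat O$, $O(0)=I$, so that $O\eta=\nu$. Define
\[
H=aO^TD^\flat O,\qquad\zeta=O^T(I-\nu\otimes\nu)\big(2D(u)+E_0\tau\big)\nu .
\]
These do not depend on $\theta$, and $H$ commutes with $\eta\otimes\eta$. Write
\[
\hat\sigma=O^T\sigma O=G+2a(z\otimes\eta+\eta\otimes z),
\]
where $G$ commutes with $\eta\otimes\eta$ and $z\perp\eta$. By \eqref{cell}, $L=L^\flat+O\gamma\otimes\nu$ with $\gamma=\zeta-z$. So $\hat\sigma$ solves \eqref{conf} with generator $H+K(\gamma\otimes\eta)$, that is,
\begin{equation}\label{layer}
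\dot G=HG+GH-\beta(G-I)+\mathcal B(\gamma,z),\qquad\dot z=(H+\eta\cdot H\eta-\beta)z+\Xi(G)\gamma .
\end{equation}
Here $\mathcal B$ is a constant bilinear map, and $\Xi(G)$ is the following operator on $\eta^\perp$:
\[
\Xi(G)=\frac1{4a}\big((1+a)(\eta\cdot G\eta)I-(1-a)G\big).
\]
Put $P_0=\eta\otimes\eta$ if $a>0$, and $P_0=I-\eta\otimes\eta$ if $a<0$. In both cases $\Xi(P_0)>0$.

Fix a unit vector $\xi\perp\eta$, and put $P_\mu=e^{-\mu K(\xi\otimes\eta)}P_0\,e^{-\mu K(\xi\otimes\eta)^T}\ge0$. Call \eqref{layer} \emph{unforced} when $H$, $\zeta$ and $\beta$ vanish. At $P_\mu$ we have $z=\varphi(\mu)\xi$, with $\varphi(0)=0$ and $\varphi'(0)=-\xi\cdot\Xi(P_0)\xi<0$. The unforced system moves along the curve $P_\mu$ according to $\dot\mu=\varphi(\mu)$. Hence there is $\mu_0=\mu_0(a)>0$ such that, for $0\le\mu\le\mu_0$, the unforced solution starting at $P_\mu$ converges to $P_0$ and has $\int_0^\infty\gamma\,dt=\mu\xi$.

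We study \eqref{layer} with $\hat\sigma(0)=\sigma_*+mP_\mu$. Let real reference parameters $(\bar H,\bar\zeta)$ range in a bounded subset of $C^1([0,T])$, and let $\bar\sigma_*\ge0$ range in a bounded set. Define $G_*$ by
\[
\dot G_*=\bar HG_*+G_*\bar H-\beta G_*,\qquad G_*(0)=P_0 .
\]

\begin{lemma}\label{stiff}
{\rm(a)} There are $\eps,C>0$ with the following property. For all $\bar m\ge0$, $t\le T$, and all complex parameters with
\[
\|(H-\bar H,\zeta-\bar\zeta)\|_{L^2(0,t)}+|\sigma_*-\bar\sigma_*|+\frac{|m-\bar m|}{1+\bar m}\le\eps ,
\]
the solution exists on $[0,t]$ and $|\hat\sigma|\le C(1+\bar m)$.

{\rm(b)} Let $m\to+\infty$, $\sigma_*=\bar\sigma_*$, and $(H,\zeta)\to(\bar H,\bar\zeta)$ in $L^2(0,T)$. Then $\gamma$ is bounded in $L^1(0,T)$. Uniformly for $t\in[T/2,T]$, we have $\hat\sigma(t)/m\to G_*(t)$ and $\int_0^t\phi\gamma\to\mu\phi(0)\xi$ for every continuous $\phi$.
\end{lemma}

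\begin{proof}
For the real reference parameters $\hat\sigma\ge0$, and $\gamma\cdot z\le|\bar\zeta|^2/4$ gives
\[
\frac d{dt}\tr\hat\sigma\le2|\bar H|\tr\hat\sigma+a^2|\bar\zeta|^2+\beta n .
\]
For $\bar m$ in a bounded interval, (a) follows from this and continuous dependence.

Let $\bar m$ be large, and fix a small $\eps_1>0$. On bounded intervals of the time $\bar mt$, the matrix $\hat\sigma/\bar m$ solves the unforced system up to terms whose coefficients tend to zero in $L^1$ as $\bar m\to\infty$. Choose $T'$ large, then $\eps\le\eps_1$ small, then $\bar m$ large. We obtain $|\hat\sigma|\le C\bar m$ up to $t_0=T'/\bar m$, and
\[
|\hat\sigma(t_0)/\bar m-G_*(t_0)|\le\eps_1,\qquad\Big|\int_0^{t_0}\gamma-\mu\xi\Big|\le\eps_1,\qquad\int_0^{t_0}|\gamma|\le C .
\]
The matrix $G_*$ has the same kernel as $P_0$ and is uniformly positive on its range. So there are $c,c_1>0$ such that the Hermitian part of $\Xi(G)$ is at least $c\bar m$ whenever $|G/\bar m-G_*|\le c_1$. As long as this holds after $t_0$, the second equation of \eqref{layer} gives
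\[
\sup|z|^2+\bar m\int_{t_0}^t|z|^2\le C(\eps_1^2\bar m^2+\bar m).
\]
The first equation then gives $|G/\bar m-G_*|\le C(\eps_1+\bar m^{-1})$, with $C$ independent of $\eps_1$. For small $\eps_1$ this closes the bootstrap and proves (a).

In the situation of (b), $\eps_1$ is arbitrary, so $\hat\sigma/m\to G_*$. The vector $\tilde\gamma=\bar\zeta-z$ satisfies
\[
\dot{\tilde\gamma}+\Xi(G)\tilde\gamma=-\Xi(G)(\zeta-\bar\zeta)+\dot{\bar\zeta}-(H+\eta\cdot H\eta-\beta)z .
\]
Since $cm\le\Xi(G)\le Cm$, we get $\|\gamma\|_{L^1(t_0,T)}\le C\eps_1+o(1)$. This proves (b).
\end{proof}

\subsection{Inserting layers into a smooth solution}

Let $(\bar u,\bar\tau)$ be a smooth solution of \eqref{m} on $[0,T]$ with $\bar\sigma_0\ge0$. Regard it as a multiscale solution independent of $\theta$. Barred quantities refer to it. Let $\dot A^\flat=L^\flat A^\flat$, $A^\flat(0)=I$, and put $s=n+2$.

\begin{proposition}\label{insert}
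Let $\psi\in C_c^\infty(\R^n;[0,1])$, and let $g_M\in C^\infty(\T;[0,1])$ satisfy $|\supp g_M|=O(M^{-2})$. For large $M$, the data
\[
u_0=\bar u_0,\qquad\sigma_0=\bar\sigma_0(y)+M\psi(y)^{2s}g_M(\theta)P_\mu
\]
give a multiscale solution on $[0,T]$. As $M\to\infty$, $X\to\bar X$ uniformly. On the set where $\psi=g_M=1$, uniformly for $t\in[T/2,T]$,
\[
|\sigma|/M\to|G_*|,\qquad A\to\bar A^\flat(I+\mu\,\xi\otimes\eta).
\]
\end{proposition}

\begin{proof}
Since $\dot\nu=-(I-\nu\otimes\nu)(\nabla u)^T\nu$, the multiscale system has the form \eqref{gen}, with unknowns $u$ and $(\tau,\nu)$. It therefore has a local solution. Let $\tau_h$ be the common value of $\tau$ for $\theta\notin\supp g_M$, and put $\Theta=E_0\tau-\tau_h$. Then
\[
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\Pi=\dv(\tau_h+\Theta),\qquad\dot\tau_h=\mathcal C(\tau_h,\nabla u+\cP_\nu\Theta).
\]
Initially $\|\Theta\|_s=O(M^{-1})$. Suppose that $\|\Theta\|_s\le M^{-1/4}$ on $[0,t]$. Lemma \ref{local}(b) and continuity give
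\begin{equation}\label{host}
\|(u-\bar u,\tau_h-\bar\tau,\nu-\bar\nu)\|_{L^\infty_tH^s}+\|\nabla(u-\bar u)\|_{L^2_tH^s}\le CM^{-1/4}.
\end{equation}
So composition with $X$ and with $X^{-1}$ is bounded on $H^s$, and $O-I$ is bounded in $L^\infty_tH^s$. The map $y\mapsto(H,\zeta)(\cdot,y)$ is bounded in $H^s(\R^n;L^2(0,t))$. It is within $o(1)$ of $(\bar H,\bar\zeta)$ in $L^\infty(\R^n;L^2(0,t))$.

Put $m=M\psi^{2s}g_M$ and $\lambda=\log(1+m)$. The matrix $\hat\sigma(t)$ is a holomorphic function of $(H,\zeta,\sigma_*,\lambda)$, with $(H,\zeta)\in L^2(0,t)$. By Lemma \ref{stiff}(a) and Cauchy's inequalities, its derivatives of order at most $s$, at the actual parameters, are bounded by $CM$. For $1\le k\le s$,
\[
|\nabla_y^km|\le CM^{k/2s}m^{1-k/2s},\qquad\text{hence}\qquad|\nabla_y^k\lambda|\le CM^{k/2s}.
\]
Now apply the chain rule. In each term, the derivatives of $\lambda$ contribute at most $CM^{1/2}$. All but one of the other factors have order at most $s/2$, and are bounded by Sobolev's embedding. Since $\tau=\tau_h$ for $y\notin\supp\psi$, we get $\|\tau(t,\cdot,\theta)-\tau_h(t)\|_s\le CM^{3/2}$. Consequently
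\[
\|\Theta(t)\|_s\le CM^{3/2}|\supp g_M|\le CM^{-1/2}.
\]
This closes the bootstrap. By \eqref{host} and Lemmas \ref{celllemma} and \ref{local}(a), the solution extends to $[0,T]$.

As in \eqref{shear}, $A=A^\flat(I+\omega\otimes\eta)$ with $\dot\omega=(A^\flat)^{-1}O\gamma/|(A^\flat)^{-T}\eta|$. The limits now follow from \eqref{host} and Lemma \ref{stiff}(b).
\end{proof}

We first use this to create a large deformation by a small change of the datum.

\begin{lemma}\label{stretch}
Let $\bar\tau_0\in\cX_q\cap H^\infty$ have a smooth solution on $[0,T]$, and let $y_0\in\R^n$ and $\rho,\eps>0$. There are $\tau_0\in\cX_q\cap H^\infty$ within distance $\eps$ of $\bar\tau_0$, and a unit vector $\xi$, such that the solution of \eqref{m} is smooth on $[0,T]$ and
\[
\sup_{[0,T]}|X(t,y_0)-\bar X(t,y_0)|<\eps,\qquad\sup_{[T/2,T]}|A(t,y_0)^{-T}\xi|<\rho .
\]
\end{lemma}

\begin{proof}
Start from any unit $\xi$ and choose $\eta\perp\xi$. Since $\bar L^\flat\bar\nu-\dot{\bar\nu}\parallel\bar\nu$, we have $\bar A^\flat\eta\parallel\bar\nu$, and so $(\bar A^\flat)^{-T}\xi\perp\bar\nu$. On the other hand $\bar A=\bar A^\flat(I+\bar\omega\otimes\eta)$ shows that $\bar A^{-T}\xi-(\bar A^\flat)^{-T}\xi\parallel\bar\nu$. Thus $|(\bar A^\flat)^{-T}\xi|\le|\bar A^{-T}\xi|$. For the unit vector $\xi_1=(1+\mu_0^2)^{-1/2}(\xi+\mu_0\eta)$ it follows that
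\[
\big|\big(\bar A^\flat(I+\mu_0\xi\otimes\eta)\big)^{-T}\xi_1\big|\le(1+\mu_0^2)^{-1/2}|\bar A^{-T}\xi| .
\]
Apply Proposition \ref{insert} with $\mu=\mu_0$, $\psi(y_0)=1$, $g_M(0)=1$ and $|\supp g_M|\le M^{-q-1}$. Then apply Proposition \ref{real} with $\vartheta=-\phi_N(y_0)$. Take $M$ large and then $N$ large. The datum and the trajectory of $y_0$ change as little as we wish. The supremum of $|A^{-T}\xi_1|$ over $[T/2,T]$ at $y_0$ is at most $(1+\mu_0^2)^{-1/4}$ times that of $|\bar A^{-T}\xi|$. Since $\mu_0$ depends only on $a$, finitely many repetitions prove the lemma.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th2}}

For an open ball $B$ and an integer $k\ge1$, consider the data in $\cX_q$ for which every weak solution on $[0,1/k]$ satisfies $\int_0^{1/k}\!\int_B|\tau|^q>k$. Let $\mathcal U_{B,k}$ be the interior of this set. By Baire's theorem, applied to all $k$ and all rational balls, it suffices to prove that $\mathcal U_{B,k}$ is dense.

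Smooth compactly supported data are dense in $\cX_q$. Fix one, and fix $\eps\in(0,1)$. Choose $T\le1/k$ so small that its solution is smooth on $[0,T]$ and the trajectory of the centre $y_0$ of $B$ stays in $B$. Let $\rho\in(0,1)$. Lemma \ref{stretch} and continuity provide a datum within distance $\eps$, with a smooth solution $(\bar u,\bar\tau)$ on $[0,T]$, a unit vector $\eta$, and a small ball $B'\ni y_0$ such that
\[
\bar X([0,T]\times B')\Subset B,\qquad|\bar A^{-T}\eta|<\rho\quad\text{on }[T/2,T]\times B' .
\]

We insert one more family of layers, with this direction $\eta$ and with $\mu=0$. We have $\tr\bar H=0$ and $\eta\cdot\bar H\eta=-a\frac d{dt}\log|\bar A^{-T}\eta|$. Hence
\[
G_*=e^{-\beta t}|\bar A^{-T}\eta|^{-2a}\eta\otimes\eta\quad(a>0),\qquad\det G_*|_{\eta^\perp}=e^{-(n-1)\beta t}|\bar A^{-T}\eta|^{2a}\quad(a<0).
\]
In both cases
\begin{equation}\label{gain}
|G_*|\ge e^{-\beta}\rho^{-2|b|/(n-1)}\qquad\text{on }[T/2,T]\times B' .
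\end{equation}

Take $\psi$ supported in $B'$ and equal to one on half of it. Take $g_M$ equal to one on an arc of length $\eps^q|B'|^{-1}M^{-q}$, and supported in an arc twice as long. Since $q\ge2$, Proposition \ref{insert} applies. Fix $M$ large, and apply Proposition \ref{real} with $N$ large. The phase $N\eta\cdot y$ becomes equidistributed as $N\to\infty$. So the new datum belongs to $\cX_q$ and is within $C\eps$ of $\bar\tau_0$. By \eqref{gain}, its smooth solution satisfies
\[
\int_0^T\!\!\int_B|\tau|^q\ge c\,T\eps^q\rho^{-2|b|q/(n-1)},
\]
where $c$ and $C$ depend only on $n,b,q,\beta$. Since $b\ne0$, the right side exceeds $k$ if $\rho$ was chosen small enough. By Proposition \ref{ws}, the new datum lies in $\mathcal U_{B,k}$. Thus $\mathcal U_{B,k}$ is dense, and Theorem \ref{th2} is proved.\hfill$\square$

\end{document}
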